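\documentclass[10pt]{article}
\usepackage{amsfonts,amsthm,amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{introthm}{Theorem}
\newtheorem{intropro}[introthm]{Problem}
\newtheorem{introcor}[introthm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}

\newcommand{\XX}{\mathfrak X}
\newcommand{\YY}{\mathfrak Y}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\kk}{\mathfrak k}
\newcommand{\ft}{\mathfrak t}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\Aff}{\mathrm{Aff}}
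\newcommand{\Bun}{\mathrm{Bun}^{ss}}
\newcommand{\git}{/\!\!/}
\newcommand{\toto}{\rightrightarrows}

\begin{document}
\title{A Trichotomy for Shifted Poisson Structures on Complex Stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the symplectic locus of a $(+1)$-shifted Poisson structure on a smooth complex algebraic stack with a proper good moduli space. Up to coverings and finite gerbes, it is the product of an abelian factor and of simple factors, each of which is rational, trigonometric or elliptic. The rational and trigonometric factors are the targets of ordinary and of twisted group valued momentum maps. The simply laced elliptic factors of rank at least two are the stacks of semistable principal bundles on elliptic curves. There are two main steps.

(1) We prove that the Poisson structure and properness together force a canonical flat orbifold, attached to the symplectic locus, to be complete.

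(2) We classify the simple complete $(+1)$-shifted symplectic stacks of rank at least three. Up to coverings and finite gerbes, they correspond bijectively to irreducible finite, affine and elliptic root systems.

As a special case, we obtain a decomposition theorem of Beauville--Bogomolov type for $(+1)$-shifted symplectic stacks.
\end{abstract}

\section{Introduction}

Among the shifted symplectic and Poisson structures of \cite{PTVV,CPTVV,Pr}, those of shift $+1$ have a classical meaning: the stacks which carry them are the targets of momentum maps. They are presented by quasi-symplectic groupoids \cite{Xu} and by quasi-Poisson groupoids \cite{IPLGX}. Bonechi, Ciccoli, Laurent-Gengoux and Xu \cite{BCLX} developed the Morita theory of quasi-Poisson groupoids. They attached to such a groupoid a morphism $\Pi^\#:L_\XX[1]\to T_\XX$ and a rank, and thereby a notion of non-degeneracy. Safronov \cite{Saf} compared quasi-Poisson groupoids with the shifted Poisson structures of algebraic geometry.

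A complex simple group $G$ gives three well known non-degenerate examples:
$$[\g^*/G],\qquad [G/G],\qquad \Bun_G(E).$$
The first is the target of ordinary momentum maps. The second is the target of the group valued momentum maps of \cite{AMM}, and has variants $[G\kappa/G]$ in which conjugation is twisted by a diagram automorphism $\kappa$. The third is the stack of semistable $G$-bundles on an elliptic curve \cite{PTVV}. The three are commonly seen as a rational, a trigonometric and an elliptic version of one object \cite{BN}, in parallel with the Belavin--Drinfeld trichotomy for classical $r$-matrices \cite{BD}. For $r$-matrices, however, the trichotomy is a classification theorem. This suggests the following

\begin{intropro}\label{problem}
Is there an intrinsic trichotomy for $(+1)$-shifted Poisson stacks? Can a group and an elliptic curve be recovered from the Poisson structure alone?
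\end{intropro}

Some global hypothesis is needed, since any stack which is \'etale over a symplectic one is symplectic. We impose compactness. By an \emph{algebraic stack} we always mean a smooth connected Artin stack of finite type over $\CC$ with affine diagonal. Let $\XX$ be such a stack, with a good moduli space $q:\XX\to X$ in the sense of \cite{Al} and a $(+1)$-shifted Poisson structure. Let $\mathfrak D$ be the closed locus where $\Pi^\#$ is not a quasi-isomorphism. The \emph{symplectic locus} of $\XX$ is the open substack
$$\XX^\circ=q^{-1}(X^\circ),\qquad X^\circ=X\setminus q(\mathfrak D).$$
It is non-empty as soon as one closed point is non-degenerate. The three examples above all occur as symplectic loci with $X$ proper (take $G$ adjoint in the second; see Section \ref{sec:examples}).

We classify up to \emph{isogeny}, that is, up to coverings and finite gerbes which preserve the symplectic structure (Definition \ref{def:isogeny}). Isogenies and equivalences are holomorphic.

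\begin{introthm}\label{thm:main}
Let $\XX$ be a $(+1)$-shifted Poisson algebraic stack with a proper good moduli space, and assume $\XX^\circ\neq\emptyset$. Then $\XX^\circ$ is isogenous to a product of $(+1)$-shifted symplectic stacks
$$[\ft_0^*/T_0]\times\XX_1\times\dots\times\XX_m ,$$
where $T_0$ is an algebraic torus and each $\XX_i$ is of one of the following kinds.
\begin{enumerate}
\item[(i)] Rational: $\XX_i=[\g^*/G]$, with $G$ simple.
\item[(ii)] Trigonometric: $\XX_i=[G\kappa/G]$, with $G$ simple and $\kappa$ a diagram automorphism.
\item[(iii)] Elliptic: $\XX_i$ has a compact moduli space, and its stabilizers are governed by an irreducible elliptic root system $R_i$. If $R_i$ has rank at least two, it determines $\XX_i$ up to isogeny. If in addition it is of type $A$, $D$ or $E$, one can take $\XX_i=\Bun_G(E)$, with $G$ simple of that type and $E$ an elliptic curve.
\end{enumerate}
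\end{introthm}

Elliptic root systems were introduced by Saito \cite{Sa}; ours come with their period lattice in $\CC$. In the types which are not simply laced, there are more of them than the stacks $\Bun_G(E)$ account for. Our second theorem says that in rank at least three all of them occur. It concerns a class of holomorphic stacks, the \emph{simple complete} ones, which contains the factors $\XX_i$ and is defined in Sections \ref{sec:complete} and \ref{sec:roots}.

\begin{introthm}\label{thm:class}
For $r\ge3$, isogeny classes of simple complete $(+1)$-shifted symplectic stacks of rank $r$ are in bijection with isomorphism classes of irreducible finite, affine and elliptic root systems of rank $r$. For $r=2$, the map from the former to the latter is injective.
\end{introthm}

Here are two consequences. The first is an analogue of the Beauville--Bogomolov decomposition. The second shows how much a single stabilizer can determine.

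\begin{introcor}\label{cor:BB}
Let $\XX$ be a $(+1)$-shifted symplectic algebraic stack with a proper good moduli space. Then all the factors $\XX_i$ are elliptic. A finite covering of $\XX$ has as moduli space the product of a compact complex torus and of weighted projective spaces.
\end{introcor}

\begin{introcor}\label{cor:E8}
In Theorem \ref{thm:main}, assume that some non-degenerate closed point has stabilizer $G=E_8$. Then $\XX^\circ$ is equivalent, as a symplectic stack, to $[\g^*/G]$, to $[G/G]$, or to $\Bun_G(E)$ for some elliptic curve $E$.
\end{introcor}

Let us describe the proofs and their sources. The stack $\XX^\circ$ is locally of the form $[\kk^*/K]$ with $K$ reductive, and its maximal tori sweep out a flat orbifold. This is the complex counterpart of the linearization theorem and the affine structure of Zung \cite{Zu}, and of the Weyl resolution of Crainic, Fernandes and Mart\'inez Torres \cite{CFM3}. Two stacks with the same flat orbifold and the same roots differ by a class of degree two. This idea comes from the symplectic gerbes of \cite{CFM2} and from the work of Donagi and Gaitsgory \cite{DG}. The sheaf of coefficients is a holomorphic version of one studied by Knop \cite{Kn}, who proved that its higher cohomology vanishes on convex sets.

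The first new point is that the flat orbifold is complete. Its parallel vector fields extend across the degenerate locus by means of $\Pi^\#$, and the Jacobi identity makes them tangent to that locus. The trichotomy then comes from the fact that a discrete subgroup of $\CC$ has rank $0$, $1$ or $2$.

The second new point is the computation of the relevant cohomology in the elliptic case. Here the base is compact, and no convexity argument applies. We project it onto an alcove, as Li and Nadler \cite{LN} do for $\Bun_G(E)$, and pass to the central extension of the elliptic Weyl group which appears in \cite{Lo,Sa,BS}. The cohomology then becomes that of a simplex relative to some of its faces, and one computation covers all types. It is carried out in the Appendix.

We end with some comments on scope. The closest earlier classification that we know of is linear: van Roosmalen \cite{vR} showed that connected abelian $1$-Calabi--Yau categories are derived equivalent to nilpotent $\CC[t]$-modules or to coherent sheaves on an elliptic curve. We do not classify the elliptic factors of rank one, and we do not decide whether every elliptic root system of rank two occurs. We also do not prove that the stacks constructed for Theorem \ref{thm:class} are algebraic.

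\section{Reductive $(+1)$-shifted symplectic stacks}

In this section we set up the local theory, and express in cohomological terms the ways of gluing the local models. Orbifolds are complex, have a Hausdorff coarse space, and need not be effective. Their sheaves and cohomology are those of the orbifold, not of the coarse space.

\subsection{The local model}

Let $\Gamma\toto M$ be a holomorphic Lie groupoid, and let $\partial$ be its simplicial differential on forms. A quasi-symplectic structure \cite{Xu} is a pair $\omega\in\Omega^2(\Gamma)$, $H\in\Omega^3(M)$ with $\partial\omega=0$, $d\omega=\partial H$ and $dH=0$, such that $\omega$ induces a quasi-isomorphism $T_\XX\to L_\XX[1]$ on $\XX=[M/\Gamma]$. The local primitives of $H$ form a $\Gamma$-equivariant torsor under the sheaf of closed $2$-forms.

Accordingly, a $(+1)$-shifted symplectic structure on a holomorphic stack is a non-degenerate torsor of this kind. Equivalences and their $2$-morphisms are those of stacks equipped with a torsor. In terms of groupoids, an equivalence is locally a Morita morphism $\phi:\Gamma\to\Gamma'$ together with $\beta\in\Omega^2(M)$ such that $\phi^*(\omega',H')=(\omega+\partial\beta,H+d\beta)$. A natural transformation $\sigma:M\to\Gamma'$ changes $\beta$ by $\pm\sigma^*\omega'$. From now on, ``symplectic'' means $(+1)$-shifted symplectic.

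Let $K$ be a connected complex reductive group. The \emph{local model} is $[\kk^*/K]$, presented by the coadjoint action groupoid with
$$\omega_K=d\langle\xi,k^{-1}dk\rangle,\qquad H=0 .$$
Let $T\subset K$ be a maximal torus, $W_K$ the Weyl group, and $\Lambda=\ker(\exp:\ft\to T)$. We identify $\ft^*$ with the $T$-fixed part of $\kk^*$, so that $\kk^*\git K=\ft^*/W_K$. Roots $\alpha$ are regarded as elements of $\mathrm{Hom}(\Lambda,\ZZ)\subset\ft^*$, and coroots $\alpha^\vee$ as elements of $\Lambda$.

An open subset of a representation $N$ of $K$ is \emph{saturated} if it is the preimage of an open subset of $N\git K$. Germs are always taken over saturated neighborhoods. We use two standard facts.

\begin{enumerate}
\item[(E)] Let $K_c\subset K$ be a maximal compact subgroup, and let $D$ range over the balls about $0$ for a $K_c$-invariant Hermitian norm on $N$. The sets $K\cdot D$ form a basis of saturated neighborhoods of $0$. Every $K_c$-equivariant holomorphic map from $D$ to a complex $K$-manifold extends uniquely to a $K$-equivariant holomorphic map on $K\cdot D$ \cite{He,Sj}.
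\item[(S)] For $\xi\in\ft^*$, the stabilizer $K_\xi$ is connected and reductive. The map $\eta\mapsto\xi+\eta$ identifies the germ of $[\kk_\xi^*/K_\xi]$ at $0$ with the germ of $[\kk^*/K]$ at $\xi$ \cite{Lu1}. It pulls $\omega_K$ back to $\omega_{K_\xi}$, because $\langle\xi,k^{-1}dk\rangle$ is closed on $K_\xi$.
\end{enumerate}

\begin{lemma}\label{lem:darboux}
Every quasi-symplectic structure on $K\ltimes U$, where $U=K\cdot D\subset N$, is equivalent near $0$ to the local model.
\end{lemma}
\begin{proof}
The radial homotopy operator $h$ of $U$ commutes with $\partial$. After a gauge transformation by $hH$, we have $H=0$ and $d\omega=0$. The restriction of $\omega$ to $K\times\{0\}$ is a multiplicative $2$-form on a group, and so it vanishes. Hence $\omega=d\lambda$, where $\lambda=h\omega$ is multiplicative.

Separating the components of the equation $\partial\lambda=0$, we find
$$\lambda_{(k,u)}=\langle f(u),k^{-1}dk\rangle+c(k)_u,$$
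where $f:U\to\kk^*$ is equivariant and $c:K\to\Omega^1(U)$ satisfies $c(kl)=l^*c(k)+c(l)$. Let $b$ be the average of $c$ over $K_c$. Then $c(l)=b-l^*b$ for $l\in K_c$, and therefore for $l\in K$. A gauge transformation by $\pm db$ thus turns $\omega$ into $f^*\omega_K$. Subtracting the invariant element $f(0)$ does not change this form. Non-degeneracy says that $df_0$ is invertible. By (E), applied to the local inverse, $f$ is an isomorphism of germs.
\end{proof}

Let $\cP$ be the group of germs at $0$ of holomorphic functions $f$ on $\ft^*$ such that
\begin{equation}\label{eq:P}
f-f\circ s_\alpha\in\ZZ\alpha^\vee\qquad\text{for all roots }\alpha .
\end{equation}
Averaging over $W_K$ shows that these are the sums of an invariant germ and of a linear function $\ell\in\ft$ with $\alpha(\ell)\in\ZZ$ for all $\alpha$. The latter condition says that $\exp\ell$ is central in $K$.

\begin{lemma}\label{lem:rigid}
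\begin{enumerate}
\item[(i)] A germ of symplectic equivalence $[\kk^*/K]\to[\kk'^*/K']$ which sends $0$ to $0$ is isomorphic to the one induced by an isomorphism $K\to K'$. If $K=K'$ and it induces the identity on $\kk^*\git K$, it is isomorphic to the identity.
\item[(ii)] Restriction to $\ft^*$ identifies the germs of automorphisms of the identity equivalence with the maps $\exp(df):\ft^*\to T$, $f\in\cP$. They therefore form the group $\cP/(\CC\oplus\Lambda)$.
\end{enumerate}
\end{lemma}
\begin{proof}
An equivariant map $\eta:\kk^*\to\kk$ satisfies $\eta(\xi)\in\kk_\xi$, as one sees on the dense set of regular semisimple elements. It is thus the same as a basic $1$-form on $\kk^*$. The bisection $\exp\eta$ pulls $\langle\xi,k^{-1}dk\rangle$ back to $d\langle\xi,\eta(\xi)\rangle-\eta$, so that
\begin{equation}\label{eq:exp}
(\exp\eta)^*\omega_K=-d\eta .
\end{equation}

(i) The underlying map of stacks is a $K$-equivariant principal $K'$-bundle with an equivariant map to $\kk'^*$. A point of its fiber over $0$ gives an isomorphism $K\cong K'$, and is fixed by the resulting diagonal action of $K$. Linearizing the action of $K_c$ at that point and using (E), we obtain an equivariant section. The equivalence is then given by an equivariant map $f:\kk^*\to\kk^*$ with $f(0)=0$, and a closed $2$-form $\beta$ with $f^*\omega_K-\omega_K=\partial\beta$.

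The map $f$ preserves $\ft^*$, and $\partial\beta$ vanishes on $T\times\ft^*$. Hence $f-\mathrm{id}$ is constant on $\ft^*$, and so $f=\mathrm{id}$. It follows that $\beta$ is basic. It is the differential of the basic form $h\beta$, and can be removed by \eqref{eq:exp}. Finally, an automorphism of $K$ which acts trivially on $\kk^*\git K$ is inner, and constant bisections pull $\omega_K$ back to zero.

(ii) Such an automorphism is an equivariant map $\sigma:\kk^*\to K$ with $\sigma(\xi)\in K_\xi$ and $\sigma^*\omega_K=0$. By (E), $\sigma=z\exp\eta$, with $z$ central, $\eta$ basic and $\eta(0)=0$. By \eqref{eq:exp}, the condition on $\sigma$ says that $\eta$ is the differential of an invariant function. Chevalley's restriction theorem concludes the proof.
\end{proof}

\begin{definition}
A \emph{reductive symplectic stack} is a holomorphic symplectic stack $\XX$ with a morphism to an orbifold $B$, whose germ at each point of each chart of $B$ is equivalent to the germ at $0$ of some $[\kk^*/K]\to\kk^*\git K$. Its \emph{rank} is $r=\dim B$. Its \emph{moduli space} is the coarse space of $B$.
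\end{definition}

Thus $r$ is the common rank of the groups $K$. It should not be confused with the rank of a Poisson structure in \cite{BCLX}. The isotropy of $B$ records the component groups of the stabilizers of closed points.

\begin{proposition}\label{prop:alg}
A symplectic algebraic stack with a separated good moduli space $X$ is a reductive symplectic stack with moduli space $X$.
\end{proposition}
\begin{proof}
By \cite[Theorem 4.12]{AHR}, the stack is, \'etale locally on $X$, the quotient of a smooth affine variety by a reductive group. By Luna's slice theorem \cite{Lu1}, it is therefore analytically locally $[U/G]$, with $G$ reductive and $U$ a saturated neighborhood of $0$ in a representation. Cover $X$ by such charts, small enough for Lemma \ref{lem:darboux}. Let $\mathfrak U\to B_0$ be the disjoint union of the maps $[U/G^0]\to U\git G^0$. By (S), it is a reductive symplectic stack.

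The stacks $[K\cdot D/K]$ are simply connected. Hence, over any open subset of $B_0$, finite coverings of $\mathfrak U$ are the same as finite coverings of that subset. Applied to the pieces of $\mathfrak U\times_\XX\mathfrak U$, this shows that the groupoid $\mathfrak U\times_\XX\mathfrak U\toto\mathfrak U$ is pulled back from an \'etale groupoid $B_1\toto B_0$. The quotient $B$ of the latter has the charts $[(U\git G^0)/\pi_0G]$, and $\mathfrak U\to B_0$ descends to $\XX\to B$.
\end{proof}

\subsection{The flat orbifold}

\begin{definition}
A \emph{cameral structure} on a complex manifold is an atlas with values in quotients $\ft^*/W_K$, subject to the following condition. Near each point, every transition map is induced by an affine isomorphism $(\ft^*,\xi)\to(\ft'^*,\xi')$ whose linear part is an isomorphism between the root data of $K_\xi$ and $K'_{\xi'}$. A \emph{cameral orbifold} is an orbifold with compatible cameral structures on its charts.
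\end{definition}

By (S) and Lemma \ref{lem:rigid}, the base of a reductive symplectic stack is a cameral orbifold.

Let $B$ be any cameral orbifold. The orbifolds $[\ft^*/W_K]$ glue to an orbifold $\pi:\cC\to B$, which we call the \emph{flat orbifold} of $B$. It carries a flat affine structure, a local system $\Lambda$ of parallel $1$-forms, and a finite root system at each point. After forgetting the roots, $\cC$ is itself a cameral orbifold.

Let $\Aff$ be the sheaf of affine functions on $\cC$ with differential in $\Lambda$. Let $\cL=\cL_B$ be the subsheaf of $\pi_*(\cO_\cC/\Aff)$ defined at each point by \eqref{eq:P}. We introduce two complexes of sheaves on $B$, placed in degrees $0$ and $1$:
$$\cK=[\cO_B\to\cL],\qquad \cK'=[\cO_B/\CC\to\cL].$$
Their cohomology sheaves are constructible. At a point with group $K$, those of $\cK'$ have stalks $\Lambda^{W_K}$ and $\pi_0Z(K)$. On $\cC$ we have $\cK_\cC\simeq\Aff$ and $\cK'_\cC\simeq\Lambda$.

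Suppose that only finitely many root data occur on $B$. Then the cones of $\cK\to R\pi_*\Aff$ and $\cK'\to R\pi_*\Lambda$ have cohomology sheaves killed by a fixed integer. Consequently,
\begin{equation}\label{eq:torsion}
H^k(B,\cK)\to H^k(\cC,\Aff)\quad\text{and}\quad H^k(B,\cK')\to H^k(\cC,\Lambda)\quad\text{have torsion kernels.}
\end{equation}

\subsection{Twisted forms}

By a \emph{stack over $B$} we mean a reductive symplectic stack with base $B$ which induces the given cameral structure.

\begin{proposition}\label{prop:forms}
There is a class $o(B)\in H^3(B,\cL)$ which vanishes if and only if a stack over $B$ exists. In that case $H^2(B,\cL)$ acts freely and transitively on the equivalence classes of stacks over $B$. The class and the action commute with \'etale pull-back.
\end{proposition}
\begin{proof}
Stacks equipped with a torsor satisfy descent. Hence the stacks over the charts of $B$ form a sheaf of $2$-groupoids $\mathfrak F_B$. It has objects locally. Any two objects are locally equivalent, since an isomorphism of root data lifts to an isomorphism of groups. By Lemma \ref{lem:rigid}, any two equivalences are locally isomorphic, and the automorphisms of an equivalence form the sheaf $\cL$. Thus $\mathfrak F_B$ is a $2$-gerbe banded by $\cL$. The statement is the classification of such $2$-gerbes and of their sections \cite[\S7.2.2]{Lur}.
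\end{proof}

We write $\XX^c$ for the twist of $\XX$ by $c\in H^2(B,\cL)$.

For a stack $\XX$ over $B$, let $\XX^{ab}$ be the stack of pairs formed by a point of $\XX$ and an $r$-dimensional algebraic subtorus of its stabilizer. In the local model it is $[\ft^*/N_K(T)]$. With the pull-back of the symplectic structure, it is therefore a stack over $\cC$. In particular, it is a gerbe over $\cC$ banded by the torus with lattice $\Lambda$. We denote its Dixmier--Douady class by $d(\XX)\in H^3(\cC,\Lambda)$.

\begin{lemma}\label{lem:ab}
\begin{enumerate}
\item[(i)] The image of $o(B)$ in $H^3(\cC,\cL_\cC)$ is zero.
\item[(ii)] Up to sign, $d(\XX^c)-d(\XX)$ is the image of $c$ under the composite $H^2(B,\cL)\to H^3(B,\cK')\to H^3(\cC,\Lambda)$.
\item[(iii)] If $\XX$ is as in Proposition \ref{prop:alg}, then $\Lambda$ has finite monodromy and $d(\XX)$ is torsion.
\end{enumerate}
\end{lemma}
\begin{proof}
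The assignment $\XX\mapsto\XX^{ab}$ is a morphism of $2$-gerbes $\pi^{-1}\mathfrak F_B\to\mathfrak F_\cC$, banded by $\pi^{-1}\cL_B\to\cL_\cC$. The target has a global section, given by the symplectic torus bundle $T^*\cC/\Lambda$. This proves (i) and (ii).

For (iii), consider an \'etale chart $[U/G]$ as in \cite[Theorem 4.12]{AHR}, and pass to connected components of $G$ and $U$. The $r$-dimensional subtori of stabilizers of points of $U$ are all conjugate in $G$. Indeed, this holds locally over $U\git G$ by the slice theorem, and $U\git G$ is connected. If $T$ is one of them, then $\XX^{ab}$ is given on this chart by $[U^T/N_G(T)]$.

Hence $\XX^{ab}$ is algebraic. Its rigidification $\cC$ along the tautological torus is a smooth Deligne--Mumford stack, over which $\XX^{ab}$ is an algebraic gerbe. The torus splits on a finite \'etale cover of a dense open substack, whose fundamental group surjects onto that of $\cC$. So the monodromy is finite. On the finite covering of $\cC$ which splits the torus, the gerbe is given by $r$ classes in $H^2_{\text{\'et}}(-,\mathbb G_m)$. This group is torsion for a regular noetherian Deligne--Mumford stack \cite[Proposition 2.5]{AM}. By transfer, $d(\XX)$ is torsion.
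\end{proof}

\begin{definition}\label{def:isogeny}
\emph{Isogeny} is the equivalence relation on connected reductive symplectic stacks generated by equivalences and by the following operations:
\begin{enumerate}
\item[(i)] pull-back along a covering or a finite gerbe $B'\to B$;
\item[(ii)] rigidification along a finite subgroup $Z\subset H^0(B,\cL)$.
\end{enumerate}
\end{definition}

The second operation replaces each local model $[\kk^*/K]$ by $[\kk^*/(K/Z)]$. It enlarges $\Lambda$, and leaves $B$, the roots and the coroots unchanged.

\section{Completeness of the symplectic locus}\label{sec:complete}

This section contains the only use of the Poisson structure outside its symplectic locus. We need three known facts about a $(+1)$-shifted Poisson structure on an algebraic stack.

\begin{enumerate}
\item[(P1)] Non-degenerate Poisson structures are equivalent to symplectic structures, the underlying maps between $L_\XX[1]$ and $T_\XX$ being mutually inverse \cite[\S3.2]{CPTVV}, \cite{Pr}.
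\item[(P2)] On a chart $[U/G]$ with $U$ smooth affine and $G$ connected, the Poisson structure is given by a quasi-Poisson structure on $G\ltimes U$ \cite{Saf}. The map which $\Pi^\#$ induces in degree zero is then given by the dual anchor $\rho_*:\g^*\otimes\cO_U\to T_U$. If the stack has dimension zero, a point is non-degenerate exactly when $\rho+\rho_*$ is surjective there, $\rho$ being the anchor \cite[\S6]{BCLX}.
\item[(P3)] The map $\rho+\rho_*$ is the anchor of a Courant algebroid, the double of the associated quasi-Lie bialgebroid \cite{IPLGX,Ro}. Its image $\mathcal F\subset T_U$ is therefore closed under the Lie bracket.
\end{enumerate}

\begin{definition}
A connected reductive symplectic stack is \emph{complete} if $\Lambda$ has finite monodromy and the flat orbifold $\cC$ is geodesically complete.
\end{definition}

\begin{theorem}\label{thm:complete}
Under the hypotheses of Theorem \ref{thm:main}, the stack $\XX^\circ$ is complete and $d(\XX^\circ)$ is torsion.
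\end{theorem}
\begin{proof}
By (P1) and Proposition \ref{prop:alg}, $\XX^\circ$ is a connected reductive symplectic stack. In particular $\dim\XX=0$. By Lemma \ref{lem:ab}, the class $d(\XX^\circ)$ is torsion and the monodromy is finite. Choose a parallel Hermitian metric on $\cC$. It suffices to find $\varepsilon>0$ such that every unit speed geodesic exists for time $\varepsilon$.

Cover the whole of $\XX$ by charts $[U/G]$ as in \cite[Theorem 4.12]{AHR}, and pass to connected components of $G$ and $U$. The maps $U\git G\to X$ are open, and their images cover $X$. Fix one chart, and let $U^\circ$ be the dense open preimage of $X^\circ$. As in the proof of Lemma \ref{lem:ab}, there is an $r$-dimensional torus $T\subset G$ such that every closed orbit in $U^\circ$ meets $U^T$. Put
$$Z=Z_G(T),\qquad Y=U^T\git Z .$$
By \cite{Lu2}, the map $Y\to U\git G$ is finite, and a point of $U^T$ has a closed $Z$-orbit if and only if it has a closed $G$-orbit. The map $Y\to U\git G$ is dominant, hence surjective.

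Let $Y^\circ$ be the preimage of $X^\circ$. Near a closed orbit in $U^\circ$ with stabilizer $K$, the stack $[U^T/Z]$ is $[\ft^*/Z_K(T)]$. Thus $Y^\circ$ is a manifold, and it is locally a chart of $\cC$. Its parallel vector fields are trivialized by $\ft^*$.

We claim that these vector fields extend to $Y$ and are tangent to $Y\setminus Y^\circ$. Since $Z$ is reductive and acts trivially on $\ft$, there is a linear map $\chi\mapsto\tilde\chi$ extending each $\chi\in\ft^*$ to a $Z$-invariant element of $\g^*$. The map $\mathrm{coker}\,\rho^\vee\to\mathrm{coker}\,\rho$ induced by $\rho_*$ comes from a morphism on the stack, and so it is $G$-equivariant. Hence $\mathcal F$ is $G$-stable, and $\rho_*(\tilde\chi)$ is $Z$-invariant modulo the image of $\rho$. Applying the Reynolds operator of $Z$, we obtain a $Z$-invariant section $v_\chi$ of $\mathcal F$ with the same class in $\mathrm{coker}\,\rho$.

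This vector field is tangent to $U^T$, and descends to a derivation of $\cO(Y)$. At a point of $U^T$ with closed orbit in $U^\circ$ and stabilizer $K$, the symplectic form identifies the normal space to the orbit with $\kk^*$. By (P1), the class of $v_\chi$ there is $\tilde\chi|_\kk=\chi$, up to a sign fixed by conventions. So $v_\chi$ extends the parallel vector field $\pm\chi$.

By (P3), $v_\chi$ preserves $\mathcal F$, and hence the Fitting ideal of $T_U/\mathcal F$. By (P2), this ideal cuts out the degenerate locus. The derivation $v_\chi$ of $\cO(Y)$ therefore preserves the ideal of the image in $Y$ of the degenerate part of $U^T$. By the criterion for closed orbits recalled above, this image is $Y\setminus Y^\circ$. This proves the claim.

Extend the $v_\chi$, linearly in $\chi$, to an affine space containing $Y$. Their flows preserve both $Y$ and $Y^\circ$. They exist for a uniform time when the initial point and $\chi$ stay in compact sets. The metric induces a norm on $\ft^*$ for each of the finitely many components of $Y^\circ$. Finally, $X$ is compact, so it is covered by the images of finitely many compact subsets of varieties $Y$ as above. This gives $\varepsilon$.
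\end{proof}

\section{Root systems of complete symplectic stacks}\label{sec:roots}

We now attach a root system to a complete stack, and bring the base of the stack to a normal form.

\subsection{The trichotomy for root systems}

\begin{definition}
Let $V$ be a complex affine space, and let $\Lambda$ be the $\ZZ$-span of a basis of its linear forms. A \emph{root system} is a set $R$ of affine functions $a$ with $da\in\Lambda$, each equipped with a vector $\alpha=\alpha_a\in\mathrm{Hom}(\Lambda,\ZZ)$ such that $da(\alpha)=2$. We require that:
\begin{enumerate}
\item[(i)] the reflections $s_a(v)=v-a(v)\alpha$ preserve the set of pairs $(a,\alpha)$;
\item[(ii)] each \emph{wall} $\{a=0\}$ comes from exactly two pairs $\pm(a,\alpha)$;
\item[(iii)] the group $W$ generated by the $s_a$ acts properly discontinuously, and its linear part $\overline W$ is finite.
\end{enumerate}
Isomorphisms are affine isomorphisms which match the pairs $(a,\alpha)$. They are not required to preserve $\Lambda$.
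\end{definition}

The vectors $\alpha$ form a finite root system, possibly non-reduced, whose type we call the type of $R$. Its decomposition gives
\begin{equation}\label{eq:split}
V=V_0\times V_1\times\dots\times V_m,\qquad R=R_1\sqcup\dots\sqcup R_m,\qquad W=W_1\times\dots\times W_m .
\end{equation}
We say that $R$ is \emph{irreducible} if $V_0$ is a point and $m=1$. In that case the \emph{adjoint lattice} is the largest possible $\Lambda$. It consists of all the linear forms which are integral on the vectors $\alpha$.

Let $R$ be irreducible, and let $V_\QQ$ be the rational span of the $\alpha$. It is an absolutely irreducible $\overline W$-module. The rational span of the translations in $W$ is therefore of the form $V_\QQ\otimes H$, for a $\QQ$-subspace $H\subset\CC$. Since these translations form a discrete group, $H$ is spanned by a discrete subgroup of $\CC$. We call $R$ \emph{finite}, \emph{affine} or \emph{elliptic} according as $\dim_\QQ H$ is $0$, $1$ or $2$.

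The finite group $\overline W$ has a fixed point on $V/(V_\QQ\otimes H)$. So we can choose an origin for which $W\subset(V_\QQ\otimes H)\rtimes\overline W$. In the finite case, $R$ is thus an ordinary root system. In the affine case, $W$ is an affine Weyl group acting on the real form $V_\QQ\otimes\RR H$. Then $R$ is determined by an affine Cartan matrix and one non-zero complex number, namely the constant value of the primitive positive relation among the simple roots. In the elliptic case, $V/W$ is compact.

\begin{example}\label{ex:ADE}
Let $R$ be of type $A$, $D$ or $E$ and of rank at least two. Choose roots $a$ lifting a base of the finite root system, and take their common zero as the origin. Since $\overline W$ is transitive on the finite root system, $R=\{\alpha^\vee+h\mid h\in H_R\}$ for one set $H_R\subset\CC$ containing $0$. If $da(\alpha_b)=-1$, then $a\circ s_b=a+b$. Thus $H_R$ is a discrete subgroup of $\CC$, and it determines $R$.
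\end{example}

\subsection{The normal form of the base}

A root system defines a cameral orbifold $B_R$ with flat orbifold $[V/W]$. Its charts are $[(V/W_v^0)/(W_v/W_v^0)]$. Here $W_v$ is the stabilizer of $v$, and $W_v^0$ is the subgroup generated by the $s_a$ with $a(v)=0$. The orbifold $B_R$ is simply connected, because $W$ is generated by the $s_a$.

The following proposition is proved in the Appendix.

\begin{proposition}\label{prop:coh}
Let $R$ be irreducible of rank $r$, equipped with its adjoint lattice. There is a compatible family of finite gerbes $B_{R,n}\to B_R$, for $n\ge1$, with $B_{R,1}=B_R$, and there are classes $\theta_n\in H^2(B_{R,n},\ZZ)$, with the following properties.
\begin{enumerate}
\item[(i)] The class $\theta_n$ pulls back to $k\theta_{nk}$. We have $H^1(B_{R,n},\ZZ)=H^3(B_{R,n},\ZZ)=0$, and $H^2(B_{R,n},\ZZ)=\ZZ\theta_n$ is torsion free. If $R$ is not elliptic, then $B_{R,n}=B_R$ and $\theta_n=0$.
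\item[(ii)] $H^2(B_{R,n},\cL)=0$, unless $R$ is elliptic of rank one.
\item[(iii)] If $R$ is elliptic and $r\ge3$, every torsion class in $H^3(B_R,\cL)$ vanishes on some $B_{R,n}$.
\end{enumerate}
\end{proposition}

For a general root system, we put $B_{R,n}=V_0\times\prod_iB_{R_i,n}$, with lattice $\Lambda_0\oplus\bigoplus_i\Lambda_i$. Here $\Lambda_0$ is any lattice for $V_0$, and $\Lambda_i$ is the adjoint lattice of $R_i$.

The coarse space of $B_{R,n}$ is a finite quotient of the product of a Stein manifold and a compact torus, the latter coming from the elliptic factors. An irreducible reflection representation has no invariants in its positive exterior powers. Hence $H^k(B_{R,n},\cO)=0$ for $k\geq1$, and
\begin{equation}\label{eq:LK}
H^k(B_{R,n},\cL)\cong H^{k+1}(B_{R,n},\cK)\qquad(k\ge1).
\end{equation}

Now let $\XX$ be a complete stack over $B$, and let $B_{\rm eff}$ be the effective orbifold underlying $B$. Its flat orbifold is complete. It is therefore $[V/\Gamma]$, where $\Gamma$ is a properly discontinuous group of affine maps with finite linear part. Each local coroot extends along its wall. The local root data thus assemble into a $\Gamma$-invariant root system $R$ on $V$, and $W$ is a normal subgroup of $\Gamma$. We call $R$ the \emph{root system of $\XX$}. Neither operation of Definition \ref{def:isogeny} changes it. We call $\XX$ \emph{simple} if $R$ is irreducible.

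\begin{lemma}\label{lem:normal}
A complete stack with root system $R$ is isogenous to a stack over $B_{R,n}$ for some $n$. If its class $d$ is torsion, so is that of the new stack.
\end{lemma}
\begin{proof}
The map $B_R\to B_{\rm eff}$ is a covering with group $\Gamma/W$. After pulling back, we may assume that $B$ is a finite gerbe over $B_R$. Since $B_R$ is simply connected, this gerbe is given by a class in $H^2(B_R,Z(F))$, where $F$ is its band. By Proposition \ref{prop:coh}(i), the class vanishes on $B_{R,n}$ when $n$ is a multiple of $|F|$. A section of the pulled back gerbe is a finite covering of it. We thus obtain a stack over the orbifold $B_{R,n}$.

It remains to change the lattice. Let $\Lambda_0$ be the projection of $\Lambda$ to the linear forms on $V_0$. Then $\Lambda$ has finite index in $\Lambda'=\Lambda_0\oplus\bigoplus_i\Lambda_i$. The finite group $\Lambda'/\Lambda$ consists of global sections of $\cL$, and we rigidify along it. The class $d$ is natural under all these operations.
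\end{proof}

\section{Classification up to isogeny}

We can now prove Theorem \ref{thm:class}, and split a complete stack into simple ones.

\begin{proof}[Proof of Theorem \ref{thm:class}]
Let two simple complete stacks have the same root system $R$, which is not elliptic of rank one. By Lemma \ref{lem:normal}, they are isogenous to stacks over a common $B_{R,n}$. These are equivalent, by Propositions \ref{prop:forms} and \ref{prop:coh}(ii). This proves injectivity. Note that the argument also covers finite and affine root systems of rank one.

Finite and affine root systems are realized in Section \ref{sec:trig}. Let $R$ be elliptic of rank at least three. By \eqref{eq:LK}, we may regard $o(B_R)$ as an element of $H^4(B_R,\cK)$. Its image in $H^4(\cC,\Aff)$ is zero by Lemma \ref{lem:ab}(i). So it is torsion, by \eqref{eq:torsion}. By Proposition \ref{prop:coh}(iii), $o(B_{R,n})=0$ for some $n$. There is therefore a stack over $B_{R,n}$. It is complete, and its root system is $R$.
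\end{proof}

\begin{theorem}\label{thm:split}
Let $\XX$ be a complete stack such that $d(\XX)$ is torsion, and decompose its root system as in \eqref{eq:split}. Then $\XX$ is isogenous to $[\ft_0^*/T_0]\times\XX_1\times\dots\times\XX_m$, where $\XX_i$ is simple and complete with root system $R_i$.
\end{theorem}
\begin{proof}
By Lemma \ref{lem:normal}, we may assume that $\XX$ is a stack over $B=\prod_{i=0}^mB_i$, where $B_0=V_0$ and $B_i=B_{R_i,n}$ for $i\geq1$. Put $\XX_0=[\ft_0^*/T_0]$, a stack over $B_0$.

For $i\ge1$, let $\iota_i:B_i\to B$ be given by a point, lying on no wall, in a chart of the product of the other factors. Taking the product with the local model at that point gives a morphism $\mathfrak F_{B_i}\to\iota_i^{-1}\mathfrak F_B$. It is banded by the inclusion $\cL_{B_i}\to\iota_i^{-1}\cL_B$. This inclusion has a retraction $\varrho_i$, given by restriction of functions. Hence $o(B_i)=\varrho_i\iota_i^*o(B)=0$.

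Choose stacks $\XX_i$ over $B_i$, put $\YY=\prod_{i=0}^m\XX_i$, and write $\XX=\YY^c$. After twisting each $\XX_i$ by $\varrho_i\iota_i^*c$, we may assume that
\begin{equation}\label{eq:restr}
\varrho_i\iota_i^*c=0\qquad(1\le i\le m).
\end{equation}

By Proposition \ref{prop:coh}(i), $H^3(B,\CC)=0$. Together with \eqref{eq:LK}, this shows that $H^2(B,\cL)$ injects into $H^3(B,\cK')$. The same holds after replacing $n$ by any multiple. Since the lattice is a direct sum, $\cK'$ is quasi-isomorphic to the direct sum of the pull-backs of the complexes $\cK'_{B_i}$. Their cohomology sheaves in degree zero are torsion free. Writing $\theta^{(j)}$ for the class $\theta_n$ of $B_j$, the K\"unneth formula therefore gives
$$H^3(B,\cK')=\bigoplus_{i\geq1}\Big(H^3(B_i,\cK')\oplus\bigoplus_{j\ne i}\theta^{(j)}\,H^1(B_i,\cK')\Big),$$
where $j$ runs over the elliptic factors. By \eqref{eq:restr}, the image of $c$ has the form $\sum_{j\neq i}\theta^{(j)}y_{ij}$.

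By Lemma \ref{lem:ab}(ii), the image of $c$ in $H^3(\cC,\Lambda)$ is $\pm(d(\XX)-\sum_id(\XX_i))$. Restrict this class to the $i$-th factor and project to $\Lambda_i$. The result is zero by \eqref{eq:restr}, and so $d(\XX_i)$ is torsion. The image of $c$ in $H^3(\cC,\Lambda)$ is then torsion. By \eqref{eq:torsion}, so are all the $y_{ij}$.

Let $k$ annihilate the $y_{ij}$. On $B_{R,nk}$, each $\theta^{(j)}$ becomes divisible by $k$, and $c$ vanishes. Thus $\XX$ and $\YY$ have equivalent pull-backs to $B_{R,nk}$.
\end{proof}

\section{Examples}\label{sec:examples}

In this section we compute the root systems of the classical stacks. This completes the proofs of the results stated in the Introduction. Throughout, $G$ is simple and simply connected, and $b$ is a non-zero invariant symmetric form on $\g$. We use the fact that an \'etale affine map from a vector space to a connected flat orbifold is its universal covering.

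\subsection{Rational and trigonometric stacks}\label{sec:trig}

The stack $[\g^*/G]$ is complete, and its root system is that of $G$. So all irreducible finite root systems occur.

Let $\kappa$ be a diagram automorphism of $G$. The quasi-symplectic groupoid of \cite{Xu} for the group $G\rtimes\langle\kappa\rangle$ makes $[G\kappa/G]$ a symplectic algebraic stack, with an affine good moduli space. For $\xi\in\ft^\kappa$, the stabilizer of $\exp(\xi)\kappa$ is reductive with maximal torus $T^\kappa$. Its roots correspond to the real roots of the affine Lie algebra of $(\g,\kappa)$ which vanish at $\xi$. See \cite[Chapter 8]{Kac}, and \cite{Kn,Me} for the compact form.

On $T^\kappa\times T^\kappa\kappa$, the $2$-form is a constant multiple of $b(d\xi\wedge k^{-1}dk)$. Hence $\ft^\kappa\to\cC$ is affine and \'etale. The stack is therefore complete, and its root system is affine, with the Cartan matrix of that Lie algebra. Every affine Cartan matrix arises in this way \cite[Chapters 7 and 8]{Kac}. Rescaling $b$ rescales the remaining complex parameter. So all irreducible affine root systems occur.

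\subsection{Bundles on an elliptic curve}\label{sec:ell}

Let $E=\CC/H_E$. The stack $\Bun_G(E)$ has a proper good moduli space \cite{AHH}, and $b$ and $dz$ give it a symplectic structure \cite{PTVV}. The $T$-bundles of degree zero are parametrized by $E\otimes\Lambda$. If $P$ is one of them, the automorphism group of the induced $G$-bundle is reductive with maximal torus $T$. Its roots are the $\alpha$ for which $\alpha(P)$ is trivial.

The pairing between $H^0(E,\ft\otimes\cO)$ and $H^1(E,\ft\otimes\cO)$ is given by $b$ and Serre duality, and it does not depend on $P$. Hence $\ft\to E\otimes\Lambda\to\cC$ is affine and \'etale. The stack is complete, and its walls are given by $\alpha(v)\in H_E$.

For $G$ simply laced, the root system is thus $\{\alpha^\vee+h\mid h\in\lambda H_E\}$, with $\lambda$ proportional to $b$. By Example \ref{ex:ADE}, every elliptic root system of type $A$, $D$ or $E$ and of rank at least two occurs in this way.

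\begin{example}
Let $r\ge3$. On $\CC^r$, take the functions $\pm z_i\pm z_j+h$, with $i\neq j$ and $h\in H_E$. Label each of the four points of $E[2]$ arbitrarily by $B$, $C$ or $D$. For each $c\in\frac12H_E$, add the functions $\pm2(z_i-c)$ if its label is $B$, and the functions $\pm(z_i-c)$ if its label is $C$. With the orthogonal reflections, this is an elliptic root system. By Theorem \ref{thm:class}, it comes from a symplectic stack with a compact moduli space. The stabilizer at $(c,\dots,c)$ has type $B_r$, $C_r$ or $D_r$, as prescribed by the label. The stacks $\Bun_G(E)$ give only the labelings $BDDD$, $CCCC$ and $DDDD$.
\end{example}

\subsection{Compactified Manin pairs}

Let $(D,G')$ be an algebraic group pair, with $G'$ reductive. The quasi-Poisson structure on $G'\ltimes D/G'$ of \cite{IPLGX} and \cite[\S7.2]{BCLX} is expressed through the infinitesimal action of $D$. It therefore extends to every smooth $D$-equivariant compactification of $D/G'$, and it is degenerate on the boundary.

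Take $\mathbb P(\g^*\oplus\CC)$ for $D=G\ltimes\g^*$, or the wonderful compactification of $G_{ad}$ for $D=G_{ad}\times G_{ad}$. In both cases, the boundary is the zero set of an invariant section of an ample line bundle. The quotient of the semistable locus by $G'$ then satisfies the hypotheses of Theorem \ref{thm:main}. Its symplectic locus is $[\g^*/G]$ in the first case and $[G_{ad}/G_{ad}]$ in the second.

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Theorems \ref{thm:complete} and \ref{thm:split} decompose $\XX^\circ$ into an abelian factor and simple complete factors. The root system of each simple factor is finite, affine or elliptic. Unless it is elliptic of rank one, it determines the factor up to isogeny, by the first paragraph of the proof of Theorem \ref{thm:class}. Sections \ref{sec:trig} and \ref{sec:ell} identify the factors.
\end{proof}

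\begin{proof}[Proof of Corollary \ref{cor:BB}]
The group $\Gamma$ is now cocompact, so its translations form a lattice $L_\Gamma$ of full real rank. For $e\in L_\Gamma$ and $w\in\overline W$, the translation $e-we$ is a commutator with an element of $W$, and hence belongs to $W$. Summing over $w$, we see that every $R_i$ is elliptic. We also see that $L_0\times W$ has finite index in $\Gamma$, where $L_0=L_\Gamma^{\overline W}$.

The corresponding finite covering of $\XX$ has moduli space $V_0/L_0\times\prod_iV_i/W_i$. Each $W_i$ is an irreducible complex crystallographic reflection group whose linear part is a Weyl group. Its quotient is a weighted projective space \cite{Lo,BS}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:E8}]
The orbifold $B$ has trivial isotropy at the given point, and so it is effective. The root system $R$ has rank $8$ and contains $E_8$. It is therefore irreducible of type $E_8$, and $\Lambda$ is its adjoint lattice.

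The root system $E_8$ has no diagram automorphisms, and its root and weight lattices agree. By Example \ref{ex:ADE}, every affine map preserving $R$ then lies in $W$. Hence $\Gamma=W$ and $B=B_R$. The same argument applies to the stack with root system $R$ found in Section \ref{sec:trig} or \ref{sec:ell}. The two stacks are equivalent, by Propositions \ref{prop:forms} and \ref{prop:coh}(ii).
\end{proof}

\appendix

\section{Proof of Proposition \ref{prop:coh}}

In this appendix $R$ is irreducible of rank $r$, and $\Lambda$ is its adjoint lattice.

\subsection{Real chambers}

Let $\Sigma\subset V$ be a real form of the affine space $V$. Suppose that the walls which meet $\Sigma$ cut it in real hyperplanes, and that their reflections preserve it. Let $\Delta\subset\Sigma$ be a closed chamber of this arrangement, and let $\Xi$ be its set of simple roots. At each point of $\Delta$, the elements of $\Xi$ which vanish there form a base of the local root system.

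Condition \eqref{eq:P} defines a sheaf $\cP$ on $\Delta$. The pull-back of $\cL$ to $\Delta$ is $\cP/\Aff$. The integers
$$n_a(f)=(f-f\circ s_a)/a\qquad(a\in\Xi)$$
identify $\cP/\cO_B$ with the direct sum of the constant sheaves $\ZZ$ on the facets of $\Delta$. The pull-back of $\cK'$ is therefore quasi-isomorphic to $[\Lambda\to\cP/\cO_B]$. Since $\Delta$ and its facets are convex,
\begin{equation}\label{eq:chamber}
R\Gamma(\Delta,\cK')\simeq[\Lambda\to\ZZ^\Xi],\qquad \lambda\mapsto(\alpha_a(\lambda))_{a\in\Xi}.
\end{equation}

If $R$ is finite or affine, then $B_R$ is the manifold $V/W$. Scaling the imaginary part retracts it onto a real chamber. The cohomology sheaves of $\cK$ are constant along the orbits of this scaling. Hence $B_R$ is contractible, and $H^3(B_R,\cK)=0$ by \eqref{eq:chamber}. In view of \eqref{eq:LK}, the proposition holds in these cases. From now on, $R$ is elliptic.

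\subsection{The projection to an alcove}

Choose a non-zero $\RR$-linear map $\varphi:\CC\to\RR$ which vanishes on a non-zero element of $H$. It induces a map $\varphi:V\to V_\RR=V_\QQ\otimes\RR$. The image of $W$ in the affine group of $V_\RR$ is discrete, cocompact and generated by reflections. It is thus an irreducible affine Weyl group $W_{\rm aff}$. The kernel is a lattice $L$ of translations, of rank $r$.

Let $\cA$ be an alcove. It is a simplex, with facets $F_i$ indexed by a set $I$ of $r+1$ elements. For $J\subset I$, put $F_J=\bigcap_{j\in J}F_j$.

In a Coxeter group, a conjugation invariant set of reflections which generates the group contains every reflection, as one sees in the abelianization. So there are walls of $R$ lying over each $F_i$. They are parallel, and they are permuted by their own reflections and by $L$. Hence they form an arithmetic progression. Choose two consecutive ones, with roots $a_i,a_i'$ such that $\alpha_i'=m_i\alpha_i$ and $m_i\in\{1,2\}$. Put
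$$s_i=s_{a_i},\qquad e_i=s_{a_i'}s_{a_i}\in L .$$

Two walls which are not parallel meet. The $s_i$ therefore satisfy the Coxeter relations, and $W=L\rtimes W_{\rm aff}$. For $e\in L$, the translation $e-s_i(e)$ is a product of two reflections in walls over $F_i$, so it lies in $\ZZ e_i$. The subgroup $(\sum_i\ZZ e_i)\rtimes W_{\rm aff}$ contains every $s_a$, and hence $L=\sum_i\ZZ e_i$.

Write $s_i(e_j)=e_j-c_{ij}e_i$. The same formulas define an action of $W_{\rm aff}$ on the free group $\ZZ^I$ on the symbols $e_i$. Indeed, each braid relation can be checked on the plane spanned by $e_i,e_j$, which has a pointwise fixed complement. We obtain a central extension
$$0\to\ZZ\to\widehat W=\ZZ^I\rtimes W_{\rm aff}\to W\to1 .$$

Each $s_a$ is conjugate to some $(ke_i)s_i$, and so it lifts to an involution of $\widehat W$. The group $H^2(W_v^0,\ZZ)=\mathrm{Hom}(W_v^0,\QQ/\ZZ)$ is detected on generating reflections. The extension therefore splits over each $W_v^0$, and it does so uniquely. It follows that the $\ZZ$-gerbe $[V/\widehat W]\to[V/W]$ descends to a $\ZZ$-gerbe $S\to B_R$.

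Let $B_{R,n}$ be its reduction modulo $n$. Then $S\to B_{R,n}$ is again a $\ZZ$-gerbe, and we let $\theta_n$ be its class. This class pulls back to $k\theta_{nk}$. For any bounded complex of sheaves on $B=B_{R,n}$, there is a Gysin sequence
\begin{equation}\label{eq:gysin}
H^{k-1}(S)\to H^{k-2}(B)\xrightarrow{\ \theta_n\ }H^k(B)\to H^k(S).
\end{equation}

The map $\varphi$ induces $p:S\to\cA$. Since $V/W$ is compact, the stalks of $Rp_*$ are given by the cohomology of the fibers. Let $y$ be an interior point of $F_J$, where $J\ne I$. The stabilizer of the real form $\Sigma=\varphi^{-1}(y)$ in $\widehat W$ is $\ZZ^I\rtimes W_J$, where $W_J=\langle s_j\mid j\in J\rangle$.

Let $R_J$ be the set of roots whose walls meet $\Sigma$. Each of them is conjugate to some $\pm a_j$ or $\pm a_j'$ with $j\in J$. Their reflections generate the subgroup $\ZZ^J\rtimes W_J$. This subgroup acts on $\Sigma$ as a product of affine Weyl groups, one for each component of the Coxeter diagram of $J$. Let $\Delta_J$ be a chamber for it, with simple roots $\Xi_J$. Then
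\begin{equation}\label{eq:fiber}
p^{-1}(y)=[\Delta_J/\ZZ^{I\setminus J}].
\end{equation}

For $A\subset I$, let $U_A=\cA\setminus\bigcup_{i\in A}F_i$. For a locally closed set $C\subset\cA$, let $\ZZ_C$ be the extension by zero of the constant sheaf. Since $\Delta_J$ is contractible, \eqref{eq:fiber} gives
\begin{equation}\label{eq:Rp}
R^kp_*\ZZ=\bigoplus_{|A|=k}\ZZ_{U_A}.
\end{equation}

The sheaf $\ZZ_{U_A}\otimes\ZZ_{F_J}$ vanishes if $A$ meets $J$. Otherwise, its cohomology is that of the simplex $F_J$ relative to the facets indexed by $A$. A proper non-empty union of facets is contractible. Therefore, for disjoint $A$ and $J$,
\begin{equation}\label{eq:simplex}
H^*(\cA,\ZZ_{U_A}\otimes\ZZ_{F_J})=
\begin{cases}
\ZZ\text{ in degree }0&\text{if }A=\emptyset,\\
\ZZ\text{ in degree }r-|J|&\text{if }A\cup J=I,\\
0&\text{otherwise.}
\end{cases}
\end{equation}

Taking $J=\emptyset$, we see that $S$ has the cohomology of a sphere of dimension $2r+1$. Part (i) of the proposition now follows from \eqref{eq:gysin}. When $r=1$, one also uses that $H^3(B,\ZZ)$ is torsion for dimension reasons and injects into $H^3(S,\ZZ)=\ZZ$.

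\subsection{The vanishing theorem}

\begin{lemma}\label{lem:vanish}
If $r\ge3$, then $H^k(S,\cK')=0$ for $3\le k\le 2r-2$. If $r=2$, then $H^3(S,\cK')$ is torsion free.
\end{lemma}
\begin{proof}
We treat separately the classes given by linear functions and those given by quadratic functions.

\emph{Linear functions.} Consider the two sheaves on $\cA$ whose stalks on the interior of $F_J$ are
$$\{\ell\in\ft\mid\alpha_j(\ell)=0,\ j\in J\}\qquad\text{and}\qquad\{\ell\in\ft\mid\alpha_j(\ell)\in\ZZ,\ j\in J\}/\Lambda ,$$
where $\ft=\Lambda\otimes\CC$. The natural map between them is a two-term complex, quasi-isomorphic to $[\Lambda\to\bigoplus_i\ZZ_{F_i}]$.

The vectors $\alpha_a$ with $a\in R_J$ are integral combinations of the $\alpha_j$ with $j\in J$. Elements of the two stalks therefore define sections of $\cO/\CC$ and of $\cL$, respectively, near the fiber of $p$. So the pull-back $\cK_1$ of this complex is a subcomplex of $\cK'$.

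By the projection formula and \eqref{eq:Rp}, $Rp_*\cK_1$ is an iterated extension of copies of $\ZZ_{U_A}\otimes\ZZ_{F_J}$, placed in degree $|A|+|J|$, with $|J|\le1$. By \eqref{eq:simplex}, these contribute only to the degrees $0$, $1$, $2r$ and $2r+1$. Hence
\begin{equation}\label{eq:K1}
H^k(S,\cK_1)=0\qquad(2\le k\le2r-1).
\end{equation}

\emph{Quadratic functions.} Put $\cK_2=\cK'/\cK_1$. We first compute its cohomology on $\Delta_J$.

Consider the polynomials $f$ of degree at most two in the functions $a_j$, $j\in J$, whose Hessian $Q$ is $W_J$-invariant. For $a\in R_J$, the quotient $n_a(f)$ is then a constant. It is the value of the derivative $\partial_{\alpha_a}f$ on the wall of $a$. Modulo constants, these polynomials form a vector space whose dimension is $|J|$ plus the number of components of $J$. This number is $|\Xi_J|$.

The map $f\mapsto(n_a(f))_{a\in\Xi_J}$ is injective on this space, because a polynomial invariant under an affine Weyl group is constant. So it is bijective. Suppose that $n_a(f)$ is integral for a set of roots $a$ whose reflections generate $\ZZ^J\rtimes W_J$ and whose conjugates exhaust $R_J$ up to sign. Then $f$ is invariant modulo $\Aff$, and $n_a(f)$ is integral for all $a\in R_J$. Both $\Xi_J$ and $\{a_j,a_j'\mid j\in J\}$ are such sets.

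By \eqref{eq:chamber}, every class in $H^1(\Delta_J,\cK')$ is thus represented by a polynomial $f$ with all $n_a(f)$ integral. The map $H^*(\Delta_J,\cK_1)\to H^*(\Delta_J,\cK')$ is bijective in degree zero. In degree one it is injective, and its image consists of the classes with $Q=0$.

It follows that $H^*(\Delta_J,\cK_2)$ is concentrated in degree one. There it is the group $N_J$ of the Hessians which occur, regarded as forms on the span of the $\alpha_j$, $j\in J$. The numbers $n_{a_j}(f)$ can be adjusted freely by a linear function, and
$$n_{a_j'}(f)-m_jn_{a_j}(f)=\tfrac12Q(\alpha_j',e_j)=:k_j(Q).$$
So $N_J$ consists of the invariant forms for which all the $k_j$, $j\in J$, are integers.

Translations do not change Hessians, so $\ZZ^{I\setminus J}$ acts trivially on $N_J$. The representatives $f$ are defined on all of $V$, so the generization maps $N_J\to N_{J'}$, for $J'\subset J$, are the restrictions of forms. The groups $N_J$ thus form a sheaf $N$ on $\cA$. By \eqref{eq:fiber}, the cup product gives
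\begin{equation}\label{eq:RK2}
R^0p_*\cK_2=0,\qquad R^{k+1}p_*\cK_2=N\otimes R^kp_*\ZZ .
\end{equation}

Next we resolve $N$. The diagram of $J$ is a forest. An invariant form is determined by the numbers $k_j$, which are subject to one relation $u k_i=u'k_j$ for each edge $ij$. Here $u,u'$ are non-zero coprime integers which depend only on the edge.

If the edge is simple, an element of $\langle s_i,s_j\rangle$ carries the wall of $a_i$ to that of $a_j$. It carries $e_i$ to $\pm e_j$ and $\alpha_i'$ to $\pm\alpha_j'$, and so $|u|=|u'|=1$. Each component of $J$ has finite type, and thus has at most one edge which is not simple. The map $(k_j)\mapsto(uk_i-u'k_j)$ is therefore surjective over $\ZZ$: one solves on that edge first, and then proceeds along the tree. We obtain an exact sequence
\begin{equation}\label{eq:res}
0\to N\to\bigoplus_{i\in I}\ZZ_{F_i}\to\bigoplus_{\text{edges }ij}\ZZ_{F_{\{i,j\}}}\to0 .
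\end{equation}

By \eqref{eq:Rp}, \eqref{eq:RK2} and \eqref{eq:res}, $Rp_*\cK_2$ is an iterated extension of copies of $\ZZ_{U_A}\otimes\ZZ_{F_J}$, placed in degree $|A|+|J|$, with $|J|\in\{1,2\}$. By \eqref{eq:simplex}, these contribute only to the degrees $1$, $2$, $2r-1$ and $2r$. Together with \eqref{eq:K1}, this proves the first assertion.

Let $r=2$. In the Leray spectral sequence of $\cK_2$, the only term of total degree three is $E_2^{1,2}=H^1(\cA,N\otimes R^1p_*\ZZ)$. It is free, with one generator for each edge, and no differential can reach it. So $H^3(S,\cK_2)$ is torsion free. By \eqref{eq:K1}, it contains $H^3(S,\cK')$.
\end{proof}

\subsection{End of the proof}

Let $B=B_{R,n}$ and $r\ge2$. Since $S$ is a cohomology sphere of dimension at least five, $H^k(S,\cK)$ injects into $H^k(S,\cK')$ for $k=3,4$.

We claim that $H^3(B,\cK)\to H^3(S,\cK)$ is zero. For $r\ge3$, this follows from Lemma \ref{lem:vanish}. For $r=2$, let $\mathbb T$ be the quotient of $V$ by the translations in $W$. It is a compact torus of complex dimension two, and
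$$H^k(B,\cK')\otimes\QQ=\big(H^k(\mathbb T,\QQ)\otimes\Lambda\big)^{\overline W}.$$
The class $\theta_n$ spans $H^2(\mathbb T,\RR)^{\overline W}$, and so it is a non-zero multiple of an invariant K\"ahler class. By the hard Lefschetz theorem, multiplication by $\theta_n$ maps $H^1(B,\cK')\otimes\QQ$ onto $H^3(B,\cK')\otimes\QQ$. By \eqref{eq:gysin}, the image of $H^3(B,\cK')$ in $H^3(S,\cK')$ is torsion. It is therefore zero, by Lemma \ref{lem:vanish}. This proves the claim.

By \eqref{eq:gysin}, we now have $H^3(B,\cK)=\theta_nH^1(B,\cK)$. As $H^1(B,\cO)=0$, the group $H^1(B,\cK)$ is a quotient of $H^0(B,\cL)$. A global section of $\cL$ gives a holomorphic map $V\to\ft/\Lambda$ which is periodic under a cocompact lattice, and hence constant. By \eqref{eq:P}, its value is killed by every root. This value is trivial, since $\Lambda$ is the adjoint lattice. So $H^3(B,\cK)=0$, and part (ii) follows from \eqref{eq:LK}.

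Finally, let $r\ge3$. Then $H^3(S,\cK)=H^4(S,\cK)=0$. By \eqref{eq:gysin}, multiplication by $\theta_1$ is an isomorphism from $H^2(B_R,\cK)$ to $H^4(B_R,\cK)=H^3(B_R,\cL)$. A class of order $n$ in the latter group is thus $\theta_1y$, with $ny=0$. Its pull-back to $B_{R,n}$ is $n\theta_ny=0$. This proves part (iii). \qed

\end{document}
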